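\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*)}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\uHom}{\underline{Hom}}
\DeclareMathOperator{\uExt}{\underline{Ext}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\QGr}{QGr}
\DeclareMathOperator{\GKdim}{GKdim}
\DeclareMathOperator{\rk}{rk}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fp}{\mathfrak{p}}

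\begin{document}

\title[Skew Calabi-Yau algebras of dimension three]{The noetherian property of graded skew Calabi-Yau algebras of dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a locally finite $\mathbb{N}$-graded skew Calabi-Yau algebra of dimension three with positive Gorenstein parameter, not necessarily connected. We prove that if $\GKdim A<5$, then $A$ is noetherian, Auslander regular and Cohen-Macaulay of Gelfand-Kirillov dimension three, and is a finite direct product of prime rings. The result covers the preprojective algebras of $2$-representation infinite algebras with this growth. For connected algebras it recovers theorems of Artin, Tate, Van den Bergh and Stephenson, without using point schemes, central elements or the classification.
\end{abstract}

\maketitle

\section*{Introduction}

Skew Calabi-Yau algebras are defined by a homological condition, and the connected graded ones are the Artin-Schelter regular algebras. Many ways of building them are known, and the homological invariants of the resulting algebras can often be written down. For instance, Cao, Shen and Wang \cite{CSW} determine the minimal resolution, the Nakayama automorphism and the twisted superpotential of a graded double Ore extension, a construction of Zhang and Zhang \cite{ZZ}. As both papers point out, ring-theoretic properties are much harder to obtain. The underlying problem goes back to Artin and Schelter \cite{AS}: does the homological condition, together with polynomial growth, force an algebra to be noetherian?

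For connected algebras of dimension three the answer is yes. This is due to Artin, Tate and Van den Bergh \cite{ATV1,ATV2} for algebras generated in degree one, and to Stephenson \cite{St1,St2} in general. Their proofs rest on the classification. One attaches a curve of genus one to the algebra, maps the algebra onto a twisted homogeneous coordinate ring, and lifts the noetherian property along a normal element.

Most three-dimensional Calabi-Yau algebras met in geometry and representation theory are not connected. They are given by quivers with potentials \cite{Bo,Gi}, or as higher preprojective algebras \cite{HIO,Ke,MM}. Reyes and Rogalski \cite{RR1} proved that a locally finite graded skew Calabi-Yau algebra of dimension two is noetherian exactly when it has finite Gelfand-Kirillov dimension, which extends the result of \cite{BGL} on tame preprojective algebras. In dimension three there is no classification, even of the quivers that occur (see \cite{GR,RR2}). The noetherian property has been established for particular families, such as consistent dimer algebras \cite{Br} and noncommutative quadrics \cite{V}, by means of a large center or an explicit curve. We know of no earlier general result, even for coherence. Coherence of higher preprojective algebras was conjectured by Minamoto, and it fails when dimension and growth are unrestricted \cite{Ge}.

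Our main result is the following. All the terms are explained in Section \ref{sec: prelim}.

\begin{theorem}[Theorem \ref{thm: main}]\label{thm: intro main}
Let $A$ be a locally finite $\mathbb{N}$-graded skew Calabi-Yau algebra of dimension three with positive Gorenstein parameter. If $\GKdim A<5$, then $A$ is left and right noetherian, $\GKdim A=3$, $A$ is Auslander regular and Cohen-Macaulay, and $A$ is a finite direct product of prime rings.
\end{theorem}

Nothing is assumed about the degrees of the generators, the Nakayama automorphism, the center or zero divisors, and $A_0$ need not be semisimple. For a quiver with a homogeneous potential, the growth hypothesis depends only on the graded quiver and the degree of the potential. So the theorem applies to all Calabi-Yau potentials of that degree at once (Example \ref{exa: potentials}).

By a theorem of Minamoto and Mori \cite{MM}, the noetherian property reduces to the next statement.

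\begin{theorem}[Theorem \ref{thm: Pi noetherian}]
Let $\Lambda$ be a $2$-representation infinite algebra with preprojective algebra $\Pi$. If $\GKdim\Pi<5$, then $\Pi$ is left and right noetherian.
\end{theorem}

The proof takes place in the derived category of $\Lambda$. Following Minamoto \cite{Mi}, we treat certain complexes as coherent sheaves on a noncommutative surface. At the start they are not known to form an abelian category. We first show that the structure sheaf has no zero-dimensional subsheaf, by adapting Mukai's lemma on rigid sheaves \cite{Mu}, which Kuleshov and Orlov used on del Pezzo surfaces \cite{KO}. Next, Serre duality bounds the Euler characteristics of the one-dimensional subsheaves of any sheaf. This replaces Grothendieck's boundedness lemma \cite{Gro}, whose proof needs projections to linear spaces, and it gives coherence. Finally we show that the torsion of a sheaf is finitely generated, by counting morphisms modulo torsion.

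The bound on growth is used to make Hilbert polynomials at most quadratic. We know of no three-dimensional algebra as above whose Gelfand-Kirillov dimension is finite and at least five, but we do not exclude one. The method does not extend to dimension four.

Section 1 fixes notation and introduces sheaves and their Hilbert polynomials. Section 2 proves that sheaves form an abelian category. Section 3 contains the main theorems and their consequences. Two longer proofs, those of Lemma \ref{lem: finite sections} and Proposition \ref{prop: Ext estimates}, are postponed to Section 4.

\section{Preliminaries}\label{sec: prelim}

We work over an algebraically closed field $k$ and write $D=\Hom_k(-,k)$. A \emph{graded algebra} is $\mathbb{N}$-graded with finite dimensional components. Modules are right modules unless stated otherwise. For a graded algebra $A$, we write $\Gr A$ for the category of graded modules, $M(n)$ for the shift with $M(n)_i=M_{n+i}$, and $\uExt^i_A(M,N)=\bigoplus_n\Ext^i_{\Gr A}(M,N(n))$. All graded algebras below are finitely generated, so a finitely generated graded module has $\GKdim M=\limsup_n\log_n\sum_{i\leq n}\dim_kM_i$.

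\begin{definition}
A graded algebra $A$ is \emph{skew Calabi-Yau} of dimension $d$ if $A$ has a finite resolution by finitely generated projective graded $A^e$-modules and
$$
\uExt^i_{A^e}(A,A^e)\cong\begin{cases}0,& i\neq d,\\ A^{\mu}(l),& i=d,\end{cases}
$$
for a graded automorphism $\mu$, the \emph{Nakayama automorphism}, and an integer $l$, the \emph{Gorenstein parameter}.
\end{definition}

If $d\geq1$ and $A_0$ is semisimple, then $l\geq 1$ automatically.

\begin{definition}[\cite{MM}]
A graded algebra $A$ is \emph{AS-regular over $A_0$} of dimension $d$ and Gorenstein parameter $l\geq1$ if $A_0$ has finite global dimension, $A$ has global dimension $d$, and $\mathrm{R}\!\uHom_A(A_0,A)\cong (DA_0)(l)[-d]$ as complexes of graded left $A_0$-modules and as complexes of graded right $A_0$-modules.
\end{definition}

A skew Calabi-Yau algebra with $l\geq1$ is AS-regular over $A_0$, since
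$$
\mathrm{R}\!\uHom_A(F,A)\cong \mathrm{R}\!\uHom_{A^e}(A,A^e)\otimes^{\mathrm L}_ADF
$$
for every finite dimensional graded module $F$ (see \cite{MM,RR1}).

Let $A$ be noetherian of finite global dimension, and put $j(M)=\min\{i\mid\uExt^i_A(M,A)\neq0\}$. We call $A$ \emph{Auslander regular} if $j(N)\geq i$ for every graded submodule $N$ of $\uExt^i_A(M,A)$, and \emph{Cohen-Macaulay} if $j(M)+\GKdim M=\GKdim A$. Here $M$ runs over the nonzero finitely generated graded left and right modules.

\begin{definition}[\cite{HIO,Mi}]
Let $\Lambda$ be a finite dimensional algebra of global dimension at most two. Let $\nu=-\otimes^{\mathrm L}_\Lambda D\Lambda$ be the Serre functor of $\cD=\mathrm{D}^b(\operatorname{mod}\Lambda)$, and put $T=\nu^{-1}[2]$. Then $\Lambda$ is \emph{$2$-representation infinite} if $T^n\Lambda$ is a module for every $n\geq0$. In that case $T\cong-\otimes^{\mathrm L}_\Lambda\Theta$ for the bimodule $\Theta=\Ext^2_\Lambda(D\Lambda,\Lambda)$, and the \emph{preprojective algebra} of $\Lambda$ is the tensor algebra
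$$
\Pi=\bigoplus\nolimits_{n\geq0}\Theta^{\otimes n}=\bigoplus\nolimits_{n\geq0}T^n\Lambda .
$$
\end{definition}

The definition is left-right symmetric, and the preprojective algebra of $\Lambda^{op}$ is $\Pi^{op}$. We use the following results of Minamoto and Mori.

\begin{theorem}[{\cite[Theorems 4.2 and 4.12]{MM}}]\label{thm: MM}\leavevmode
\begin{enumerate}
\item If $\Lambda$ is $2$-representation infinite, then $\Pi$ is AS-regular over $\Lambda$ of dimension three and Gorenstein parameter one.
\item Let $A$ be AS-regular over $A_0$ of dimension three and Gorenstein parameter $l$. Then its Beilinson algebra $\Lambda=(A_{j-i})_{0\leq i,j<l}$ is $2$-representation infinite, and $\Pi$ is a Zhang twist of the $l$-th quasi-Veronese algebra of $A$. In particular, there is an equivalence $\Gr A\to\Gr\Pi$ taking $\bigoplus_{j=0}^{l-1}A(ln-j)$ to $\Pi(n)$ for all $n\in\mathbb Z$.
\end{enumerate}
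\end{theorem}

Every $\Lambda$-module has a finite projective resolution, and $\Pi$ has global dimension three. So (a) implies that for every finite dimensional graded $\Pi$-module $F$,
\begin{equation}\label{eq: finite modules}
\uExt^i_\Pi(F,\Pi)=0\quad(i\neq3),\qquad \dim_k\uExt^3_\Pi(F,\Pi)<\infty.
\end{equation}

\subsection{Notations}
From now on $\Lambda$ is $2$-representation infinite and $\GKdim\Pi<5$. For $X,Y\in\cD$ put $\Ext^i(X,Y)=\Hom_{\cD}(X,Y[i])$. We write $\hom$ and $\ext^i$ for the dimensions of these spaces, and $\chi(X,Y)=\sum_i(-1)^i\ext^i(X,Y)$. Serre duality reads
\begin{equation}\label{eq: Serre}
\Ext^i(X,Y)\cong D\Ext^{2-i}(TY,X).
\end{equation}
Since $H^i(X)=\Ext^i(\Lambda,X)$, it gives
\begin{equation}\label{eq: negative twists}
H^i(T^{-n}\Lambda)\cong DH^{2-i}(T^{n-1}\Lambda).
\end{equation}
Hence $T^{-n}\Lambda[2]$ is a module for $n\geq1$, and $H^1(T^n\Lambda)=0$ for all $n\in\mathbb Z$. For $n\geq0$, the functor $T^n$ is the derived tensor product with the bimodule $\Theta^{\otimes n}$, and $T^{-n}=\mathrm{R}\!\Hom_\Lambda(\Theta^{\otimes n},-)$. As $\Lambda$ has global dimension at most two,
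\begin{equation}\label{eq: amplitude}
T^n(\cD^{\leq0})\subseteq\cD^{\leq0},\qquad T^n(\cD^{\geq0})\subseteq\cD^{\geq-2}\qquad(n\geq0).
\end{equation}

\subsection{Sheaves}
\begin{definition}
An object $X\in\cD$ is \emph{regular} if $T^nX$ is a module for all $n\geq0$. It is a \emph{sheaf} if $T^nX$ is regular for some $n$. We write $\cC$ for the full subcategory of sheaves.
\end{definition}

For example, $T^j\Lambda$ is a sheaf for every $j\in\mathbb{Z}$. Applying a high power of $T$ shows that $\Ext^i(X,Y)=0$ for sheaves $X,Y$ unless $0\leq i\leq2$. In particular, a sheaf has cohomology only in degrees $0,1,2$.

An element of a graded $\Pi$-module is \emph{torsion} if it is killed by some $\Pi_{\geq n}$. Let $\QGr\Pi$ be the quotient of $\Gr\Pi$ by the torsion modules, as in \cite{AZ}. If $T^nX$ is regular, then
$$
X_{\geq n}:=\bigoplus\nolimits_{j\geq n}T^jX\cong(T^nX\otimes_\Lambda\Pi)(-n)
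$$
is a finitely generated graded $\Pi$-module. Its image in $\QGr\Pi$ does not depend on $n$.

\begin{lemma}\label{lem: embedding}
This construction is a fully faithful functor $\cC\to\QGr\Pi$, and it takes triangles of sheaves to short exact sequences. A morphism $f$ of sheaves is a monomorphism (resp.\ an epimorphism) in $\QGr\Pi$ if and only if $T^nf$ is injective (resp.\ surjective) for $n\gg0$. In that case its cokernel (resp.\ kernel) is a sheaf, and the short exact sequence comes from a triangle.
\end{lemma}
\begin{proof}
Since $T$ is an equivalence, the map $T^jY\to\Hom_\Lambda(\Theta,T^{j+1}Y)$ is bijective when $T^jY$ is regular. So $Y_{\geq n}$ has no torsion. A finitely generated torsion module is finite dimensional. Thus the morphisms from $X$ to $Y$ in $\QGr\Pi$ are
$$
\varinjlim\nolimits_n\Hom_{\Gr\Pi}(X_{\geq n},Y_{\geq n})=\varinjlim\nolimits_n\Hom_\Lambda(T^nX,T^nY)=\Hom_{\cD}(X,Y).
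$$
The same two facts give the description of monomorphisms and epimorphisms. The remaining assertions follow from the long exact cohomology sequence of the cone of $T^nf$.
\end{proof}

We regard $\cC$ as a full subcategory of $\QGr\Pi$, and take kernels, images and unions there. The object $\Pi(j)$ corresponds to $T^j\Lambda$. A \emph{subsheaf} is a subobject which is a sheaf.

\subsection{Hilbert polynomials}
Let $\Phi$ be the automorphism of $K_0(\cD)$ induced by $T$.

\begin{lemma}\label{lem: unipotent}
There is an integer $h\geq1$ such that $(\Phi^h-1)^3=0$.
\end{lemma}
\begin{proof}
The classes of the indecomposable projective modules form a basis of $K_0(\cD)$. For $n\geq0$, their images under $\Phi^n$ are dimension vectors of summands of $\Pi_n$. So the entries of $\Phi^n$ are $O(\dim_k\Pi_n)$. By Kronecker's theorem the eigenvalues of $\Phi$ are roots of unity, and we choose $h$ with $\Phi^h$ unipotent.

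On each residue class modulo $h$, the function $n\mapsto\chi(\Lambda,T^n\Lambda)$ is a polynomial. It equals $\dim_k\Pi_n$ for $n\geq0$, and $\dim_k\Pi_{-n-1}$ for $n<0$ by \eqref{eq: negative twists}. It is therefore positive on all of $\mathbb{Z}$, so each of these polynomials has even degree. Degree four or more would give $\GKdim\Pi\geq5$. Hence $\dim_k\Pi_n=O(n^2)$, and the assertion follows.
\end{proof}

Fix such an $h$, and put
$$
U=T^h,\qquad P=\bigoplus\nolimits_{j=0}^{h-1}T^{-j}\Lambda,\qquad \chi(X)=\chi(P,X).
$$
There are integers $\rk X$ and $\deg X$, additive on triangles, such that
\begin{equation}\label{eq: Hilbert polynomial}
\chi(U^nX)=\rk X\cdot\binom n2+\deg X\cdot n+\chi(X)\qquad(n\in\mathbb Z).
\end{equation}
In particular $\rk UX=\rk X$ and $\deg UX=\deg X+\rk X$.

Let $X$ be a nonzero sheaf. For $n\gg0$ we have $\chi(U^nX)=\sum_{j=0}^{h-1}\dim_kT^{hn+j}X>0$. So the first nonzero number among $\rk X$, $\deg X$, $\chi(X)$ is positive. The \emph{dimension} of $X$ is the degree of the polynomial \eqref{eq: Hilbert polynomial}. It is the least $e$ with $\dim_kT^nX=O(n^e)$, so it is preserved by $T$. We write $\cC_e$ for the category of sheaves of dimension at most $e$. Thus $\cC_1$ consists of the sheaves of rank zero. If $X\in\cC_0$, then $\Phi^{hn}[X]$ is a bounded polynomial in $n$, so $[UX]=[X]$.

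\section{Coherence}

In this section we prove that the kernel of a morphism of sheaves is a sheaf. We first approximate kernels by subsheaves, and then bound the subsheaves of dimension zero and one.

\subsection{Approximation of kernels}

\begin{lemma}\label{lem: saturation}
Let $Y$ be regular and let $C\subseteq Y$ be a $\Lambda$-submodule. There is a regular submodule $\overline C$ with $C\subseteq\overline C\subseteq Y$ such that $C\otimes_\Lambda\Theta^{\otimes n}\to\overline C\otimes_\Lambda\Theta^{\otimes n}$ is surjective for $n\gg0$.
\end{lemma}
\begin{proof}
Call a module $M$ \emph{nilpotent} if $M\otimes_\Lambda\Theta^{\otimes n}=0$ for some $n$. Nilpotent modules are closed under quotients and extensions. Let $\overline C/C$ be the largest nilpotent submodule of $Y/C$. Then the surjectivity is clear, and no nilpotent module maps nontrivially to $E=Y/\overline C$.

For $n\geq1$, the module $I=T^{-n}\Lambda[2]$ is nilpotent, because $T^nI=\Lambda[2]$. Hence $H^{-2}(T^nE)=\Hom(I,E)=0$, and $T^nE\in\cD^{\geq-1}$ by \eqref{eq: amplitude}. The triangle $T^n\overline C\to T^nY\to T^nE$ now shows that $T^n\overline C$ is a module.
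\end{proof}

\begin{lemma}\label{lem: kernels}
Let $f:X\to Y$ be a morphism of sheaves. Then $\Ker f$ is the union of an ascending chain of subsheaves $K_i\subseteq X$ with $\hom(P,X/K_i)\leq\hom(P,Y)$.
\end{lemma}
\begin{proof}
Let $n\geq h$ be such that $T^nX$ and $T^nY$ are regular. Apply Lemma \ref{lem: saturation} to the image $C$ of $T^nf$, and put $X_n=T^{-n}\overline C$. Then $f$ factors as an epimorphism of sheaves $X\to X_n$ followed by a morphism $X_n\to Y$. Let $K^{(n)}\subseteq\Ker f$ be the kernel of this epimorphism. It is a sheaf by Lemma \ref{lem: embedding}.

Since $T^nX_n\to T^nY$ is injective, $K^{(n)}$ contains the subobject generated by $\Ker T^nf$. So $\Ker f$ is the sum of the $K^{(n)}$. For $m\gg0$, the sheaf $K^{(n)}$ is generated by $T^mK^{(n)}\subseteq\Ker T^mf$, so $K^{(n)}\subseteq K^{(m)}$. A subsequence is therefore an ascending chain with union $\Ker f$. Finally, $T^nP$ is a module, so
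$$
\Hom(P,X_n)=\Hom_\Lambda(T^nP,\overline C)\subseteq\Hom_\Lambda(T^nP,T^nY)=\Hom(P,Y).\qedhere
$$
\end{proof}

Consequently, if $X$ satisfies the ascending chain condition on subsheaves, then the kernel, image and cokernel of every morphism from $X$ to a sheaf are sheaves.

\subsection{Sheaves of dimension zero}
The additive function $\chi$ is positive on the nonzero objects of $\cC_0$. So $\cC_0$ is an abelian category in which every object has finite length.

\begin{proposition}\label{prop: no points}
If $Z\in\cC_0$, then $\Hom(Z,T^n\Lambda)=0$ for all $n\in\mathbb Z$. In particular $\Ext^2(P,Z)=0$.
\end{proposition}
\begin{proof}
Suppose not. Then $\Hom(Z,\Lambda)\neq0$ for some simple object $Z$ of $\cC_0$. Let $\cS\subseteq\cC_0$ consist of the sheaves whose composition factors all lie in $\{T^jZ\mid j\in\mathbb Z\}$. Choose $n\geq0$ with $T^nZ$ regular, and put $Y=T^n\Lambda$. Let $C$ be maximal among the $\Lambda$-submodules of $Y$ that are regular and belong to $\cS$. Put $E=Y/C$.

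We claim that $\Hom(X,E)=0$ for every regular $X\in\cS$. Given a nonzero map $X\to E$, the pullback $X'=X\times_EY$ is an extension of $X$ by $C$. So it is regular and belongs to $\cS$. Its image in $Y$ strictly contains $C$. By Lemma \ref{lem: saturation}, this image lies in a regular submodule $C'\subseteq Y$ such that $X'\to C'$ is an epimorphism of sheaves. Then $C'\in\cS$, against the choice of $C$.

Taking $X=T^nZ$ shows that $C\neq0$. Taking $X=C$ and $X=TC$ shows that $\Hom(C,E)=0$ and, by \eqref{eq: Serre}, that $\Ext^2(E,C)=0$. We now argue as in Mukai's lemma. In the sequence
$$
\Ext^1(Y,C)\longrightarrow\Ext^1(C,C)\longrightarrow\Ext^1(C,Y),
$$
the first map is surjective and the second is injective. Their composite factors through $\Ext^1(Y,Y)=0$. Hence $\Ext^1(C,C)=0$, and $\chi(C,C)>0$.

Since $[UC]=[C]$, we have $\chi(C,U^jC)>0$ for every $j$. By \eqref{eq: Serre}, for every $j$ one of $\Hom(C,U^jC)$ and $\Hom(TU^jC,C)$ is nonzero. If the objects $T^aZ$ were pairwise non-isomorphic, both spaces would vanish for large $j$. So $T^aZ\cong Z$ for some $a>0$. But then, for $j\gg0$,
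$$
\Hom(Z,\Lambda)\cong\Hom(T^{aj}Z,\Lambda)\cong DH^2(T^{aj-1}Z)=0,
$$
a contradiction. The last assertion follows from \eqref{eq: Serre}.
\end{proof}

\begin{corollary}\label{cor: curves noetherian}
If $Z\in\cC_0$ is a subsheaf of a sheaf $V$, then $\chi(Z)\leq\hom(P,V)$. Every object of $\cC_1$ satisfies the ascending chain condition on subsheaves. Hence $\cC_1$ is a noetherian abelian category.
\end{corollary}
\begin{proof}
By Proposition \ref{prop: no points}, $\chi(Z)\leq\hom(P,Z)\leq\hom(P,V)$. Let $N_1\subseteq N_2\subseteq\cdots$ be subsheaves of $N\in\cC_1$. Their degrees are nondecreasing and at most $\deg N$, so we may assume that they are constant. Then the $N_i/N_1$ are subsheaves of $N/N_1$ of dimension zero. So the numbers $\chi(N_i/N_1)$ are bounded, and the chain terminates.
\end{proof}

\subsection{Sheaves of dimension one}
For $N\in\cC_1$ we have $\chi(U^jN)=\chi(N)+j\deg N$. Call $N$ \emph{nonnegative} if $\chi(N'')\geq0$ for every quotient sheaf $N''$ of $N$. Nonnegative sheaves are closed under quotients, extensions and the functor $U$.

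\begin{lemma}\label{lem: nonnegative}
Let $N\in\cC_1$.
\begin{enumerate}
\item $N$ has a nonnegative subsheaf $N^+$ with $\chi(N^+)\geq\chi(N)$.
\item $U^jN$ is nonnegative for $j\gg0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We show by induction on $\deg N$ that $\chi$ is bounded above on the subsheaves of $N$. Suppose first that $N$ has a subsheaf $N_1$ with $0<\deg N_1<\deg N$. Every subsheaf of $N$ is an extension of a subsheaf of $N/N_1$ by a subsheaf of $N_1$, so induction applies. Otherwise, for each subsheaf $N'$, either $N'\in\cC_0$ and $\chi(N')\leq\hom(P,N)$, or $N/N'\in\cC_0$ and $\chi(N')\leq\chi(N)$.

For (a), take a subsheaf $N^+$ on which $\chi$ is maximal. For (b), note that $\chi$ is bounded below on the quotients of $N$. Those of degree zero have $\chi\geq0$. For the others, applying $U^j$ raises $\chi$ by at least $j$.
\end{proof}

\begin{proposition}\label{prop: boundedness}
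Let $V$ be a sheaf.
\begin{enumerate}
\item The function $\chi$ is bounded above on the subsheaves of $V$ that lie in $\cC_1$.
\item An ascending chain of such subsheaves terminates if $\chi$ is bounded below on it.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Put $Y=T^{-1}P$, so that $\Ext^2(P,X)\cong D\Hom(X,Y)$, and put $j_0=\hom(P,UY)$. We claim that
\begin{equation}\label{eq: uniform vanishing}
\Ext^2(P,U^{j_0}N)=0\quad\text{for every nonnegative } N\in\cC_1.
\end{equation}
Suppose that this fails for $N$. Since $\Ext^2(P,U^jN)=0$ for $j\gg0$, there is a largest $j$ with $\Hom(U^jN,Y)\neq0$, and $j\geq j_0$. Let $N'\subseteq Y$ be the image of a nonzero morphism $U^jN\to Y$. By Proposition \ref{prop: no points}, $\deg N'\geq1$. As $U^{-j}N'$ is a quotient of $N$,
$$
\chi(UN')=\chi(U^{-j}N')+(j+1)\deg N'\geq j+1.
$$
On the other hand, $UN'$ is a quotient of $U^{j+1}N$. So $\Hom(UN',Y)=0$, that is, $\Ext^2(P,UN')=0$. Therefore
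$$
\chi(UN')\leq\hom(P,UN')\leq\hom(P,UY)=j_0 .
$$
This contradiction proves \eqref{eq: uniform vanishing}.

Now let $N\in\cC_1$ be any subsheaf of $V$. By Lemma \ref{lem: nonnegative}(a) and \eqref{eq: uniform vanishing},
$$
\chi(N)\leq\chi(N^+)\leq\chi(U^{j_0}N^+)\leq\hom(P,U^{j_0}N^+)\leq\hom(P,U^{j_0}V).
$$

(b) By (a) for $UV$, the numbers $\chi(N)+\deg N$ are bounded above on the chain. So the degrees are bounded, and eventually constant. From then on $\chi$ increases strictly at each proper inclusion, and (a) applies.
\end{proof}

\begin{theorem}\label{thm: abelian}
The kernel, image and cokernel of any morphism of sheaves are sheaves. Thus $\cC$ is an exact abelian subcategory of $\QGr\Pi$.
\end{theorem}
\begin{proof}
Let $f:X\to Y$ be a morphism, and let $K_i$ be as in Lemma \ref{lem: kernels}. The ranks of the $K_i$ are nondecreasing and at most $\rk X$, so we may assume that they are constant. Then $N_i=K_i/K_1$ is a subsheaf of $V=X/K_1$ lying in $\cC_1$. The exact sequence
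$$
\Hom(P,X/K_i)\longrightarrow\Ext^1(P,N_i)\longrightarrow\Ext^1(P,V)
$$
gives $\chi(N_i)\geq-\hom(P,Y)-\ext^1(P,V)$. By Proposition \ref{prop: boundedness}(b) the chain terminates, so $\Ker f$ is a sheaf. The rest follows from Lemma \ref{lem: embedding}.
\end{proof}

\section{The noetherian property}

\subsection{Preprojective algebras}
Call a sheaf $V$ \emph{irreducible} if $\rk V>0$ and every subsheaf of $V$ has rank $0$ or $\rk V$. Every sheaf has a finite filtration whose factors are irreducible or lie in $\cC_1$. It therefore remains to show that irreducible sheaves are noetherian.

For sheaves $X$ and $V$, put
$$
\mathcal H(X,V)=\varinjlim\nolimits_N\Hom(X,V/N),
$$
where $N$ runs over the directed set of subsheaves of $V$ that lie in $\cC_1$. A morphism $X\to V/N$ represents zero if and only if its image lies in $\cC_1$. The functor $\mathcal H(-,V)$ is left exact and vanishes on $\cC_1$. If $X$ and $V$ are irreducible, then a morphism representing a nonzero element has kernel and cokernel in $\cC_1$.

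\begin{lemma}\label{lem: H finite}
If $V$ is irreducible, then $\mathcal H(X,V)$ is finite dimensional for every sheaf $X$.
\end{lemma}
\begin{proof}
By left exactness we may assume that $X$ is irreducible.

We first show that $\mathcal H(X,X)$ is one-dimensional. Let $f:X\to X/N_0$ represent an element. By Lemma \ref{lem: nonnegative}(b), $U^jN_0$ is nonnegative for some $j$. By Proposition \ref{prop: boundedness}(b), applied to $U^jX$, there is a maximal $N\in\cC_1$ such that $N_0\subseteq N\subseteq X$ and $U^jN$ is nonnegative. Then $\Hom(N,X/N)=0$, since the preimage in $X$ of the image of a nonzero morphism would contradict maximality. So $f$ induces an endomorphism $g$ of the irreducible sheaf $X/N$.

The endomorphism algebra of $X/N$ is finite dimensional, so $\prod_i(g-\lambda_i)=0$ for some $\lambda_i\in k$. If every factor had its kernel in $\cC_1$, then so would the product, which is absurd. Hence some $g-\lambda_i$ has its image in $\cC_1$. This says that $f$ and $\lambda_i\,\mathrm{id}_X$ represent the same element of $\mathcal H(X,X)$.

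Now suppose that $f:X\to V/N_0$ represents a nonzero element of $\mathcal H(X,V)$. Its kernel and its cokernel $Z$ lie in $\cC_1$. For $N\in\cC_1$ with $N_0\subseteq N\subseteq V$, there is an exact sequence
$$
0\longrightarrow X/f^{-1}(N/N_0)\longrightarrow V/N\longrightarrow Z/Z_N\longrightarrow0,
$$
where $Z_N$ is the image of $N$ in $Z$. The sheaves $f^{-1}(N/N_0)$ are cofinal among the subsheaves of $X$ that lie in $\cC_1$. Since $Z$ is noetherian, $Z_N$ is equal to a fixed subsheaf $Z'$ for all large $N$. Applying $\Hom(X,-)$ and passing to the limit gives an exact sequence
$$
0\longrightarrow\mathcal H(X,X)\longrightarrow\mathcal H(X,V)\longrightarrow\Hom(X,Z/Z').
$$
Its outer terms are finite dimensional.
\end{proof}

The proof of the next lemma is given in Section \ref{sec: proofs}.

\begin{lemma}\label{lem: finite sections}
Let $V$ be a sheaf such that $\mathcal H(T^{-n}\Lambda,V)$ is finite dimensional for all $n\geq0$. Then $V$ has a largest subsheaf lying in $\cC_1$.
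\end{lemma}

\begin{theorem}\label{thm: Pi noetherian}
Let $\Lambda$ be $2$-representation infinite with $\GKdim\Pi<5$. Then every sheaf is a noetherian object of $\cC$, and $\Pi$ is left and right noetherian.
\end{theorem}
\begin{proof}
Let $V$ be irreducible. By Lemmas \ref{lem: H finite} and \ref{lem: finite sections}, $V$ has a largest subsheaf $N\in\cC_1$. Every proper quotient of $V/N$ lies in $\cC_1$, so it is noetherian by Corollary \ref{cor: curves noetherian}. Hence $V/N$ and $V$ are noetherian, and so are all sheaves.

A finitely presented graded $\Pi$-module $M$ is the cokernel of a map between finite sums of modules $\Pi(j)$. By Theorem \ref{thm: abelian} and Lemma \ref{lem: embedding}, there is a sheaf $X$ with $M_{\geq n}\cong X_{\geq n}$ for $n\gg0$. In particular, $M$ has no torsion in large degrees.

Let $I$ be a graded right ideal of $\Pi$. Its finitely generated graded submodules define subsheaves of $\Lambda$. Since $\Lambda$ is a noetherian sheaf, one of them, say $I'$, has $I/I'$ torsion. As $\Pi/I'$ is finitely presented, $I/I'$ is finite dimensional. So $I$ is finitely generated. An $\mathbb N$-graded ring whose graded right ideals are finitely generated is right noetherian. The same argument applies to $\Lambda^{op}$.
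\end{proof}

The proof also shows that every finitely generated graded $\Pi$-module $M$ agrees in large degrees with a sheaf $X$. We call $X$ \emph{the sheaf of $M$}. For $1\leq e\leq3$, the conditions
\begin{equation}\label{eq: growth}
\GKdim M\leq e,\qquad X\in\cC_{e-1},\qquad \dim_kM_n=O(n^{e-1})
\end{equation}
are equivalent. The following estimates are also proved in Section \ref{sec: proofs}.

\begin{proposition}\label{prop: Ext estimates}
We have $\GKdim\Pi=3$. For every finitely generated graded left or right $\Pi$-module $M$,
\begin{enumerate}
\item $\GKdim\uExt^i_\Pi(M,\Pi)\leq3-i$ for $0\leq i\leq3$;
\item $\uExt^i_\Pi(M,\Pi)=0$ for $i<3-\GKdim M$.
\end{enumerate}
\end{proposition}

\subsection{Skew Calabi-Yau algebras}
We shall use the double Ext spectral sequence (see \cite{Le}). If $A$ is a noetherian graded algebra of finite global dimension and $M$ is a finitely generated graded module, it has
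\begin{equation}\label{eq: spectral}
E_2^{p,q}=\uExt^p_{A^{op}}(\uExt^q_A(M,A),A),\qquad d_r:E_r^{p,q}\to E_r^{p+r,\,q+r-1}.
\end{equation}
Here $E_\infty^{p,q}=0$ for $p\neq q$, and the $E_\infty^{p,p}$ are the factors of a finite filtration of $M$.

\begin{theorem}\label{thm: main}
Let $A$ be a graded skew Calabi-Yau algebra of dimension three with positive Gorenstein parameter or, more generally, a graded algebra that is AS-regular over $A_0$ of dimension three. Suppose that $\GKdim A<5$. Then
\begin{enumerate}
\item $A$ is left and right noetherian, and $\GKdim A=3$;
\item $A$ is Auslander regular and Cohen-Macaulay;
\item $A$ is a finite direct product of prime rings.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) Let $M\mapsto M'$ be the equivalence of Theorem \ref{thm: MM}(b). It satisfies
$$
M'_n\cong\bigoplus_{j=0}^{l-1}M_{ln+j},\qquad\uExt^i_\Pi(M',\Pi)_n\cong\bigoplus_{j=0}^{l-1}\uExt^i_A(M,A)_{ln-j}.
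$$
So it preserves growth, and $\GKdim\Pi=\GKdim A$. Theorem \ref{thm: Pi noetherian} and Proposition \ref{prop: Ext estimates}, applied also to $A^{op}$, give (a). The two formulas show that Proposition \ref{prop: Ext estimates}, and the description \eqref{eq: growth} of $\GKdim$ by growth, hold for $A$ as well.

(b) A graded submodule $N$ of $\uExt^i_A(M,A)$ has $\GKdim N\leq3-i$, and so $j(N)\geq i$. Next, $j(M)\geq3-\GKdim M$ by Proposition \ref{prop: Ext estimates}(b). Conversely, by \eqref{eq: spectral}, $M$ is filtered by subquotients of the $E_2^{p,p}$ with $p\geq j(M)$. So $\GKdim M\leq3-j(M)$.

(c) Let $M$ and $N$ be finitely generated graded modules. An exact sequence $0\to K\to F\to N\to0$, with $F$ finitely generated and free, gives an exact sequence
$$
\uExt^i_A(M,F)\longrightarrow\uExt^i_A(M,N)\longrightarrow\uExt^{i+1}_A(M,K).
$$
By descending induction on $i$ and Proposition \ref{prop: Ext estimates}(a), we obtain
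\begin{equation}\label{eq: Ext growth}
\dim_k\uExt^2_A(M,N)_n=O(1),\qquad\dim_k\uExt^1_A(M,N)_n=O(n)\qquad(n\to\infty).
\end{equation}
Also, by Proposition \ref{prop: Ext estimates}(b), every nonzero graded submodule of a finitely generated free module has Gelfand-Kirillov dimension three.

We show that $A$ is semiprime. Otherwise, since the nilradical is graded, there is a nonzero graded ideal $I$ with $I^2=0$. Using the rank of the associated sheaves, filter $A_A$ by finitely many graded submodules so that every proper quotient of each factor has Gelfand-Kirillov dimension at most two. Since $\dim_k\uHom_A(A,I)_n=\dim_kI_n$ is not $O(n)$, there is a factor $V$ for which $\dim_k\uHom_A(V,I)_n$ is not $O(n)$.

A nonzero map $V\to I(a)$ is injective. Let $B$ be its cokernel. The exact sequence
$$
\uHom_A(I(a),I)\longrightarrow\uHom_A(V,I)\longrightarrow\uExt^1_A(B,I)
$$
and \eqref{eq: Ext growth} show that $\dim_k\uHom_A(I,I)_n$ is not $O(n)$. But the restriction $\uHom_A(A,I)\to\uHom_A(I,I)$ is zero, because $I^2=0$. So $\uHom_A(I,I)$ embeds in $\uExt^1_A(A/I,I)$, contradicting \eqref{eq: Ext growth}.

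We finish with an argument modelled on Hartshorne's connectedness theorem \cite{Ha}. Let $\fp$ be a minimal prime of $A$, and let $C$ be the intersection of the other minimal primes. These ideals are graded, and each is the left and the right annihilator of the other. Left multiplication by homogeneous generators of ${}_A\fp$ embeds $A/C$ in a finitely generated graded free module $F$. Similarly, $A/\fp$ embeds in such a module. By \eqref{eq: Ext growth}, the components of
$$
\uExt^1_A(A/C,C)\cong\uExt^2_A\bigl(F/(A/C),C\bigr)
$$
have bounded dimension in large degrees.

Left multiplication embeds $A/\fp$ in $\uHom_A(C,C)$. The exact sequence $C\to\uHom_A(C,C)\to\uExt^1_A(A/C,C)$ then embeds $B=A/(\fp+C)$ in $\uExt^1_A(A/C,C)$. Thus $\GKdim B\leq1$, and $\uExt^1_A(B,A)=0$. So the sequence
$$
0\longrightarrow A\longrightarrow A/\fp\oplus A/C\longrightarrow B\longrightarrow0
$$
splits, and $B$ embeds in a finitely generated free module. Hence $B=0$. The minimal primes are therefore pairwise comaximal, and (c) follows.
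\end{proof}

\begin{corollary}[\cite{ATV1,ATV2,St1,St2}]
A connected Artin-Schelter regular algebra of dimension three with $\GKdim A<5$ is a noetherian domain.
\end{corollary}
\begin{proof}
By Theorem \ref{thm: main}, every finitely generated graded module $M$ has a finite free resolution. So its Hilbert series is $q_M(t)$ times that of $A$, for some $q_M\in\mathbb Z[t^{\pm1}]$. The integer $q_M(1)$ is nonnegative and additive, and it vanishes exactly when $\GKdim M\leq2$. It is therefore positive on every nonzero graded right ideal. For a homogeneous element $a\neq0$, its values on $aA$ and on the right annihilator of $a$ add up to $1$. So the annihilator is zero.
\end{proof}

In the connected case, the shape of the minimal resolution of $k$ already shows that a finite Gelfand-Kirillov dimension is equal to three \cite{AS,St1}. The corollary is thus a proof of the Artin-Schelter conjecture in dimension three that does not pass through the classification. We end with an application to algebras that are not connected.

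\begin{example}\label{exa: potentials}
Let $Q$ be a finite connected quiver whose arrows have positive degrees, and let $M(t)$ be its adjacency matrix weighted by these degrees. Let $l$ be larger than all the degrees, and let $W$ be a homogeneous potential of degree $l$. Call $W$ \emph{exact} if the cohomology of its Ginzburg dg algebra is concentrated in degree zero. The Jacobian algebra $A(Q,W)$ is then Calabi-Yau of dimension three with Gorenstein parameter $l$ \cite{Gi,Ke}. Its matrix Hilbert series is
$$
\bigl(I-M(t)+t^lM(t^{-1})^T-t^lI\bigr)^{-1},
$$
which does not involve $W$.

Suppose that one exact potential of degree $l$ gives an algebra of Gelfand-Kirillov dimension three. This happens, for instance, for the positively graded quiver of a consistent dimer model \cite{Br}. By Theorem \ref{thm: main}, $A(Q,W)$ is then a prime noetherian Auslander regular Cohen-Macaulay algebra for \emph{every} exact potential $W$ of degree $l$. The potential need not be toric or generic, and the algebra need not be finite over its center.
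\end{example}

\section{Proof of Lemma \ref{lem: finite sections} and Proposition \ref{prop: Ext estimates}}\label{sec: proofs}

\begin{proof}[Proof of Lemma \ref{lem: finite sections}]
Throughout, $N$ and $N'$ denote subsheaves of $V$ lying in $\cC_1$. For $n\geq0$ put
$$
\Gamma_n=\mathcal H(T^{-n}\Lambda,V)=\varinjlim\nolimits_NH^0(T^n(V/N)).
$$
This is a finite dimensional $\Lambda$-module by hypothesis.

We first show that $\Gamma_n$ is regular. Every sheaf $Y$ lies in $\cD^{\geq0}$, as do all the $T^mY$. So $H^0(T^nY)\cong\Hom_\Lambda(\Theta^{\otimes j},H^0(T^{n+j}Y))$ for $j\geq0$. Passing to the limit gives
\begin{equation}\label{eq: Gamma}
\Gamma_n\cong\Hom_\Lambda(\Theta^{\otimes j},\Gamma_{n+j})=H^0(T^{-j}\Gamma_{n+j}).
\end{equation}
Hence there is a triangle $\Gamma_n\to T^{-j}\Gamma_{n+j}\to G$ with $G\in\cD^{\geq1}$. By \eqref{eq: amplitude}, $T^jG\in\cD^{\geq-1}$. Applying $T^j$ to the triangle shows that $T^j\Gamma_n$ is a module.

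Thus $W_n=T^{-n}\Gamma_n$ is a sheaf. For $n\geq h$, \eqref{eq: Gamma} gives
$$
\hom(P,W_n)=\sum\nolimits_{j=0}^{h-1}\dim_k\Gamma_j=:c,
$$
which does not depend on $n$. Let $n\geq h$ be so large that $T^nV$ is a module. The canonical map $T^nV\to\Gamma_n$ defines a morphism $u_n:V\to W_n$. Its kernel $N_n$ is a sheaf by Theorem \ref{thm: abelian}. These kernels have three properties.

First, $N_n\in\cC_1$. Indeed, $\Gamma_n$ is finite dimensional, so $H^0(T^n(V/N))\to\Gamma_n$ is surjective for some $N$. The kernel of this map is finite dimensional, so it is killed in $H^0(T^n(V/N'))$ for some $N'\supseteq N$. We obtain maps $\Gamma_n\to H^0(T^n(V/N'))\to T^n(V/N')$ compatible with the maps from $T^nV$. So the projection $V\to V/N'$ factors through $u_n$, and $N_n\subseteq N'$.

Second, each $N$ is contained in $N_n$ for $n\gg0$. Indeed, $T^nN$ is then a module, and it maps to zero in $H^0(T^n(V/N))$, hence in $\Gamma_n$.

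Third, $V/N_n$ is a subsheaf of $W_n$. So $\ext^1(P,N_n)\leq c+\ext^1(P,V)$, and $\chi(N_n)$ is bounded below.

If $V$ had no largest subsheaf in $\cC_1$, the first two properties would give a strictly ascending chain among the $N_n$. By the third, this contradicts Proposition \ref{prop: boundedness}(b).
\end{proof}

For Proposition \ref{prop: Ext estimates} we need two more lemmas. Call a sheaf \emph{pure} if it has no nonzero subsheaf in $\cC_1$.

\begin{lemma}\label{lem: negative maps}
If $X$ is a sheaf and $Y$ is a pure sheaf, then $\Hom(T^nX,Y)=0$ for $n\gg0$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm: Pi noetherian}, a sheaf of positive rank has a pure irreducible quotient: divide by a subsheaf maximal among those of smaller rank. So $Y$ has a finite filtration with pure irreducible factors, and $X$ has one whose factors are pure irreducible or lie in $\cC_1$. We may therefore assume that $X$ and $Y$ are both pure and irreducible.

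A nonzero morphism $T^nX\to Y$ is then a monomorphism with cokernel in $\cC_1$. So it can exist only if $\deg T^nX\leq\deg Y$. For $0\leq j<h$ we have $\deg U^qT^jX=\deg T^jX+q\rk T^jX$, which tends to infinity with $q$.
\end{proof}

\begin{lemma}\label{lem: Lambda pure}
The sheaf $\Lambda$ is pure.
\end{lemma}
\begin{proof}
Let $N$ be the largest subsheaf of $\Lambda$ in $\cC_1$. For $q\gg0$, Lemma \ref{lem: negative maps} gives $\Hom(P,U^{-q}(\Lambda/N))=0$, and \eqref{eq: negative twists} gives $\Ext^1(P,U^{-q}\Lambda)=0$. Hence $\Ext^1(P,U^{-q}N)=0$, and
$$
0\leq\chi(U^{-q}N)=\chi(N)-q\deg N .
$$
So $\deg N=0$, and $N=0$ by Proposition \ref{prop: no points}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: Ext estimates}]
All the preceding results hold for $\Lambda^{op}$ too, and we use the same notation on both sides. Each step below is proved for left and right modules at once. Write $E^iM=\uExt^i_\Pi(M,\Pi)$, and let $X$ be the sheaf of $M$.

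For $m\gg0$ we have $M_{\geq m}\cong(T^mX\otimes^{\mathrm L}_\Lambda\Pi)(-m)$. So $E^i(M_{\geq m})_n\cong\Ext^i(X,T^n\Lambda)$ for $n\geq-m$, and $E^3(M_{\geq m})=0$. By \eqref{eq: finite modules} and \eqref{eq: Serre}, $E^3M$ is finite dimensional, and
\begin{equation}\label{eq: Ext and cohomology}
(E^iM)_n\cong\Ext^i(X,T^n\Lambda)\cong DH^{2-i}(T^{-n-1}X)\qquad(i\leq2,\ n\gg0).
\end{equation}
The module $\Pi$ has no torsion. So by Lemma \ref{lem: Lambda pure}, every nonzero graded submodule of a finitely generated free module has Gelfand-Kirillov dimension three. This proves that $\GKdim\Pi=3$, as well as (a) for $i=0,3$ and (b) for $i=0$. By \eqref{eq: finite modules}, (b) also holds when $\GKdim M=0$. Three cases remain.

\smallskip
\noindent$\bullet$ \emph{Part (a) for $i=2$.} Let $L=E^2M$, with sheaf $Y$. In \eqref{eq: spectral}, $E_2^{p,3}$ is zero for $p\neq3$ and finite dimensional for $p=3$. Since $E_\infty^{0,2}=E_\infty^{1,2}=0$, it follows that $E^0L=0$ and that $E^1L$ is finite dimensional. By \eqref{eq: Ext and cohomology}, $T^{-n}Y$ is a module for all $n\gg0$.

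Choose a surjection $\Lambda^s\to T^{-n}Y$. By \eqref{eq: amplitude} it gives an epimorphism of sheaves $(T^n\Lambda)^s\to Y$. By Lemma \ref{lem: negative maps}, $Y$ has no nonzero pure quotient, so $\rk Y=0$. Moreover $\chi(Y)-q\deg Y=\chi(U^{-q}Y)\geq0$ for $q\gg0$, so $\deg Y=0$. Thus $\GKdim L\leq1$.

\smallskip
\noindent$\bullet$ \emph{Part (a) for $i=1$.} Let $L=E^1M$, with sheaf $Y$. Since $E_\infty^{0,1}=0$, the module $E^0L$ is filtered by subquotients of $E_2^{2,2}$ and $E_2^{3,3}$. So $\GKdim E^0L\leq1$. As $E^0L$ embeds in a finitely generated free module, it is zero. By \eqref{eq: Ext and cohomology} and the previous case,
$$
\chi(\Lambda,T^{-n-1}Y)\leq\dim_k(E^2L)_n=O(1)\qquad(n\to\infty).
$$
So $\chi(U^{-q}Y)$ is bounded above as $q\to\infty$, and $\rk Y=0$ by \eqref{eq: Hilbert polynomial}. Thus $\GKdim L\leq2$.

\smallskip
\noindent$\bullet$ \emph{Part (b) for $i=1$ and $\GKdim M=1$.} Here $X\in\cC_0$, so $\chi(\Lambda,T^{-n-1}X)$ is periodic in $n$. We know that $E^0M=0$ and $\GKdim E^2M\leq1$. By \eqref{eq: Ext and cohomology}, $L=E^1M$ has $\GKdim L\leq1$. Dualizing a free resolution of $M$ gives an exact sequence
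$$
0\longrightarrow F^0\longrightarrow F^1\longrightarrow G\longrightarrow0,
$$
where $F^0,F^1$ are finitely generated and free, and $L\subseteq G$. By \eqref{eq: finite modules}, $G$ has no nonzero finite dimensional submodule. So if $L\neq0$, its sheaf $Z\in\cC_0$ is a nonzero subsheaf of the sheaf $Y$ of $G$.

By \eqref{eq: negative twists}, the exact sequence gives $\Hom(P,U^{-q}Y)=0$ for $q\gg0$. But Proposition \ref{prop: no points} gives
$$
\hom(P,U^{-q}Z)\geq\chi(U^{-q}Z)=\chi(Z)>0
$$
for every $q$. This contradiction shows that $L=0$.
\end{proof}

\end{document}
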